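\documentclass[a4paper]{amsart}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{microtype}

\title{Derived equivalent fourfolds have the same zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\D}{\mathbf{D}^b}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tH}{\widetilde{H}}
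\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclarePairedDelimiter{\ang}{\langle}{\rangle}

\begin{document}
\begin{abstract}
We prove that derived equivalent smooth projective fourfolds over any field have isomorphic
$\ell$-adic Galois representations in every degree. Over a finite field they therefore have the
same zeta function, as predicted by a conjecture of Orlov.

In arbitrary dimension we show that the derived category determines the grading of cohomology
modulo four. In particular it determines the number of $\F_q$-points modulo~$q^2-1$.

The main tool is a weak form of Hodge--Riemann positivity for algebraic correspondences, valid in
all characteristics, which we deduce from the Lefschetz theorems.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
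\tableofcontents

\section{Introduction}
Orlov~\cite{orlovmotives} conjectured that smooth projective varieties with equivalent derived
categories have isomorphic rational Chow motives. Over a finite field this has a very concrete
consequence: the two varieties should have the same zeta function. Equality of zeta functions was
proved for K3 surfaces by Lieblich and Olsson~\cite{lieblicholsson}, and by Honigs for surfaces and
abelian varieties~\cite{honigs1} and then for threefolds~\cite{honigs2}; see also~\cite{acv} for the
Galois representations of threefolds. To our knowledge three is the largest dimension in which it
was known for all varieties. We settle the next case:

\begin{thm}
\label{thm:fourfolds}
Let $X$ and~$Y$ be smooth projective fourfolds over a field~$k$, and let $\ell$ be a prime
invertible in~$k$. If $\D(X)\cong\D(Y)$, then
\[
H^i(X_{\bar k},\Q_\ell)\cong H^i(Y_{\bar k},\Q_\ell)
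\]
as Galois representations, for every~$i$. In particular $X$ and~$Y$ have the same Betti numbers,
and if $k$ is finite they have the same zeta function.
\end{thm}

The difficulty is that a Fourier--Mukai transform mixes cohomological degrees. Put
\[
\tH^i(X)\coloneqq H^i\bigl(X_{\bar k},\Q_\ell(\lfloor i/2\rfloor)\bigr).
\]
The transform identifies the sums of the $\tH^i$ over all even~$i$, and over all odd~$i$. Together
with the derived invariance of~$H^1$ and hard Lefschetz this recovers every degree on a threefold.
On a fourfold it cannot separate $H^2$ from~$H^4$. We show that in any dimension there is a finer
invariant:

\begin{thm}
\label{thm:modfour}
Let $X$ and~$Y$ be smooth projective varieties over~$k$ with $\D(X)\cong\D(Y)$. Then for every
integer~$j$ there is an isomorphism of Galois representations
\[
\bigoplus_{i\equiv j\bmod 4}\tH^i(X)\cong\bigoplus_{i\equiv j\bmod 4}\tH^i(Y).
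\]
\end{thm}

Over the complex numbers it is easy to see where the extra information comes from. The transform
preserves the Mukai pairing~\cite{caldararu}, and the Hodge--Riemann relations express the signature
of this pairing as an alternating sum. Abuaf~\cite{abuaf} uses such signatures to prove derived
invariance of certain Hodge numbers, and Section~\ref{sec:derived} is an $\ell$-adic counterpart of
his argument. In positive characteristic the argument is not directly available. A form
over~$\Q_\ell$ has no signature, and the expected substitute for the Hodge--Riemann relations is one
of Grothendieck's standard conjectures~\cite{kleiman}. Hodge numbers are in fact not derived
invariants there~\cite{addingtonbragg}.

It turns out that a single consequence of positivity suffices, and that it can be proved
unconditionally. An ample class gives bilinear forms on $H^*(X)$, built from the Lefschetz
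decomposition with the Hodge--Riemann signs; we call them Hodge forms
(Definition~\ref{df:hodge}).

\begin{thm}
\label{thm:positivity}
Let $X$ and~$Y$ be smooth projective varieties over an algebraically closed field. Let
$f\colon H^*(X)\to H^*(Y)$ be induced by an algebraic cycle on $X\times Y$ with rational
coefficients, not necessarily of pure dimension. Let $f^\dagger$ be its adjoint with respect to any
Hodge forms. Then $1+f^\dagger f$ is invertible.
\end{thm}

The proof looks at the eigenvalues of the ratio of two ample classes, acting on the lowest degree of
a summand of cohomology. Hard Lefschetz says that these numbers are nonzero. Taking hyperplane
sections of products shows that they can be added and, up to an arbitrarily small error,
multiplied. So they behave like positive real numbers, and a theorem of Krivine turns this into a
ring homomorphism to~$\R$. Projective bundles then take us from divisors to arbitrary cycles, and
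exterior powers take us from the lowest degree to all degrees.

We do not prove Orlov's conjecture on Chow motives, and the question of zeta functions remains open
from dimension five on. The partial results we obtain there are collected at the end of the paper.

\section{Preliminaries}

\subsection{Notation and conventions}
Varieties are smooth, projective and geometrically connected, and equivalences are exact and linear
over the ground field. In this section and the next the ground field is algebraically closed. We
put $\K\coloneqq\overline{\Q}_\ell$, trivialise the Tate twist, and write $H^*(W)$ for \'etale
cohomology with coefficients in~$\K$. An \emph{algebraic class} is a $\Q$-linear combination of
cycle classes. An \emph{ample class} is a positive rational multiple of the class of an ample
divisor. We identify a class with the operator of multiplication by it, and omit pullbacks along
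projections. We set
\[
\eps_i\coloneqq(-1)^{i(i-1)/2},\qquad\text{so that}\qquad\eps_{i+2a}=(-1)^a\eps_i.
\]

\subsection{Lefschetz operators}
Let $A$ be an ample class on a variety~$W$ of dimension~$d$. The weak Lefschetz theorem says that
restriction to a smooth ample divisor is bijective on~$H^i$ for $i\leq d-2$. Deligne's hard
Lefschetz theorem~\cite[Th\'eor\`eme~4.1.1]{weil2} says that
$A^j\colon H^{d-j}(W)\to H^{d+j}(W)$ is bijective for $j\geq 0$. We recall its formal
consequences~\cite{kleiman}.

For $i\leq d$ let $P^i(W)\subset H^i(W)$ be the kernel of~$A^{d-i+1}$. Then $H^*(W)$ is the direct
sum of the \emph{Lefschetz pieces} $A^aP^i(W)$ with $0\leq a\leq d-i$. Under the Poincar\'e pairing
$A^aP^i$ is dual to $A^{d-i-a}P^i$ and orthogonal to all other pieces. Let $h$ act on $H^i(W)$ by
$i-d$, and define
\[
\Lambda(A^ax)\coloneqq a(d-i-a+1)A^{a-1}x\qquad\text{for }x\in P^i(W).
\]
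Then $[A,\Lambda]=h$, $[h,A]=2A$ and $[h,\Lambda]=-2\Lambda$. On a product we always use the sum of
the ample classes of the factors, unless stated otherwise. The operators $\Lambda$ and~$h$ are then
also the sums of those of the factors.

\begin{df}
\label{df:hodge}
A \emph{Hodge form} on $H^*(W)$ is a bilinear form for which the Lefschetz pieces of some ample
class~$A$ are mutually orthogonal and
\[
\ang{A^ax,A^ay}=c_{i,a}\,\eps_i\int_WA^{d-i}xy\qquad\text{for }x,y\in P^i(W),
\]
where the $c_{i,a}$ are positive rational numbers.
\end{df}

A Hodge form is nondegenerate. It is symmetric on even cohomology and alternating on odd
cohomology. The adjoint in Theorem~\ref{thm:positivity} is defined by
$\ang{fx,y}=\ang{x,f^\dagger y}$.

\subsection{Archimedean semirings}
We need the following consequence of Krivine's representation theorem~\cite{krivine}; see
also~\cite[Section~5.4]{marshall}.

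\begin{thm}[Krivine]
\label{thm:krivine}
Let $\cS$ be a commutative $\Q$-algebra. Let $T\subset\cS$ be a subset which
contains~$\Q_{\geq 0}$, is closed under addition and multiplication, and does not contain~$-1$.
Assume that for every $s\in\cS$ there is a $c\in\Q$ with $c+s\in T$. Then there is a ring
homomorphism $\cS\to\R$.
\end{thm}

\section{Positivity from the Lefschetz theorems}
This section proves Theorem~\ref{thm:positivity}. We will use the following objects throughout.

\begin{df}
A \emph{triple} $(W,R,N)$ consists of a variety~$W$, a graded $\Q$-algebra~$R$ of algebraic classes
on~$W$ containing an ample class, and a nonzero direct summand~$N$ of the graded
$R\otimes\K$-module $H^*(W)$. If $m$ is the lowest degree of~$N$, we call $N^m$ the \emph{bottom}
and $r\coloneqq\dim W-m$ the \emph{depth}. We write $R^j$ for the classes of codimension~$j$ in~$R$.
\end{df}

Let $A\in R^1$ be ample. Hard Lefschetz and the Lefschetz decomposition pass to direct summands. So
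$r\geq 0$, the module~$N$ lives in degrees $m,\dots,m+2r$, and $A^r\colon N^m\to N^{m+2r}$ is
bijective. Each $z\in R^r$ therefore defines an endomorphism
\[
z/A^r\coloneqq(A^r)^{-1}\circ z
\]
of the bottom. For fixed~$A$ these form a $\Q$-vector space $\cD(N)$ containing the identity.

Two triples have a product, with variety $W_1\times W_2$, algebra generated by $R_1$ and~$R_2$, and
module $N_1\otimes N_2$. Its bottom is the tensor product of the bottoms and its depth is
$r_1+r_2$. For degree reasons $(A_1+A_2)^{r_1+r_2}$ acts on the bottom as
$\binom{r_1+r_2}{r_1}A_1^{r_1}A_2^{r_2}$. Hence
\begin{equation}
\label{eq:tensor}
d_1\otimes d_2\in\cD(N_1\otimes N_2)\qquad\text{for }d_1\in\cD(N_1),\ d_2\in\cD(N_2).
\end{equation}

Let $\cS\subset\K$ be the set of all eigenvalues of all elements of~$\cD(N)$, as the triple and the
ample class vary. Applying~\eqref{eq:tensor} to $d_1\otimes d_2$ and to
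$d_1\otimes 1+1\otimes d_2$ shows that $\cS$ is a $\Q$-subalgebra of~$\K$. Our first aim is to map
it to~$\R$.

\subsection{Two ample classes}
We begin with depth one. Let $\cP\subset\K$ be the set of eigenvalues of the operators $\Gamma/L$,
taken over all triples of depth one and all pairs of ample classes $\Gamma,L\in R^1$. By hard
Lefschetz
\begin{equation}
\label{eq:nonzero}
0\notin\cP.
\end{equation}
Clearly $\cP$ contains the positive rationals and is stable under multiplication by them. Hyperplane
sections reduce any positive depth to this case:

\begin{lem}
\label{lem:cut}
Let $(W,R,N)$ have depth $r\geq 1$ and let $C,\Gamma,L\in R^1$ be ample. If
$C^{r-1}\Gamma x=\lambda C^{r-1}Lx$ for some nonzero~$x$ in the bottom, then $\lambda\in\cP$.
\end{lem}

\begin{proof}
We use induction on~$r$, the case $r=1$ being the definition. Let $r\geq 2$ and $d=\dim W$. Choose a
smooth ample divisor $\iota\colon Z\hookrightarrow W$ whose class is a multiple of~$C$.

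We claim that $\ker\iota^*=\ker C$ on $H^*(W)$. Since $\iota_*\iota^*$ is a nonzero multiple
of~$C$, the left side is contained in the right. In degrees below~$d$ the right side is zero by hard
Lefschetz. In degrees at least~$d$ the map~$\iota_*$ is injective, by weak Lefschetz and duality.
This proves the claim.

It follows that the Poincar\'e pairing of~$Z$ is nondegenerate on $\iota^*H^*(W)$. The orthogonal
complement of this subspace is a graded $R$-submodule, so $\iota^*H^*(W)$ is a summand of $H^*(Z)$.
The claim also shows that $\iota^*N\cong N/(N\cap\ker C)$ is a summand of $\iota^*H^*(W)$. Thus
$(Z,\iota^*R,\iota^*N)$ is a triple of depth $r-1$ with the same bottom. Using the claim once more
we get
\[
C^{r-2}(\Gamma-\lambda L)\,\iota^*x=0,
\]
and the induction hypothesis applies.
\end{proof}

\begin{prop}
\label{prop:closure}
If $\lambda,\mu\in\cP$, then $\lambda+\mu\in\cP$, and $\lambda\mu+\delta\in\cP$ for every rational
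$\delta>0$.
\end{prop}

\begin{proof}
Choose two triples of depth one, with ample classes and nonzero bottom vectors satisfying
$\Gamma_1x_1=\lambda L_1x_1$ and $\Gamma_2x_2=\mu L_2x_2$. Their product has depth two. Put
$x=x_1\otimes x_2$ and $y=L_1x_1\otimes L_2x_2$. Note that $x$ is killed by any product of two of
our divisor classes from the same factor.

For the sum, take
\[
C=L_1+L_2,\qquad\Gamma=\Gamma_1+\Gamma_2,\qquad L=\tfrac12(L_1+L_2).
\]
Then $C\Gamma x=(\lambda+\mu)y$ and $CLx=y$, so Lemma~\ref{lem:cut} applies.

For the product, take
\[
C=L_1+\Gamma_2,\qquad\Gamma=\Gamma_1+\delta L_2,\qquad L=\delta L_1+(L_2-\delta\Gamma_2).
\]
These classes are ample when $\delta>0$ is small, and
\[
C\Gamma x=(\delta+\lambda\mu)y,\qquad CLx=(1-\delta\mu)y+\delta\mu y=y.
\]
So $\lambda\mu+\delta\in\cP$ for small~$\delta$. Adding positive rationals gives the statement for
all~$\delta$.
\end{proof}

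\subsection{Arbitrary algebraic classes}
To replace a cycle by divisors we apply the Lefschetz theorems on a projective bundle, a device
going back to Bloch and Gieseker~\cite{blochgieseker}.

\begin{prop}
\label{prop:archimedean}
For every $s\in\cS$ there is a $c\in\Q$ with $c+s\in\cP$.
\end{prop}

\begin{proof}
Let $zx=sA^rx$, where $x$ is a nonzero bottom vector of a triple $(W,R,N)$ of depth~$r$ and
$z\in R^r$. If $r=0$ then $s$ is rational and there is nothing to prove, so assume $r\geq 1$.

Let $\O(1)$ be an ample line bundle whose class is a multiple of~$A$. The Chern character identifies
$K_0(W)_\Q$ with the rational Chow ring~\cite[Example~15.2.16]{fulton}. So there are
$\alpha\in K_0(W)$ and an integer $M>0$ with $\ch(\alpha)=Mz$. Every vector bundle is a quotient of
a sum of line bundles~$\O(j)$. Hence, modulo the classes of these line bundles, minus a vector
bundle is again a vector bundle. We can therefore find vector bundles $E_+$ and~$E_-$ congruent to
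$\alpha$ and~$-\alpha$. After adding trivial summands and twisting, they are ample of the same
rank~$e$, their Chern classes lie in $\Q[A,z]\subset R$, and
\[
\ch_i(E_\pm)\in\Q A^i\quad(i<r),\qquad\ch_r(E_\pm)\in\pm Mz+\Q A^r.
\]

Let $p\colon W'=\P(E_+)\times_W\P(E_-)\to W$ be the fibre product of the bundles of rank one
quotients, with tautological classes $\xi_+$ and~$\xi_-$. Put
\[
N'\coloneqq\bigoplus_{0\leq a,b<e}\xi_+^a\xi_-^bN.
\]
By the projective bundle formula $(W',R[\xi_+,\xi_-],N')$ is a triple. It has the same bottom~$N^m$
and depth $r'=r+2e-2$. Its top degree is $(\xi_+\xi_-)^{e-1}N^{m+2r}$, and $p_*$ is injective there.

The pushforward of $\xi_\pm^{e-1+i}$ from $\P(E_\pm)$ is the $i$th complete symmetric function in
the Chern roots of~$E_\pm$. It lies in $\Q A^i$ for $i<r$, and in $\pm(r-1)!\,Mz+\Q A^r$ for $i=r$.
Expanding, we find
\begin{equation}
\label{eq:segre}
p_*\bigl((u\xi_++v\xi_-)^{r'}\bigr)=G(u,v)A^r+\kappa\,(uv)^{e-1}(u^r-v^r)\,z,
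\end{equation}
where $G\in\Q[u,v]$ and $\kappa=\binom{r'}{e-1}(r-1)!\,M>0$.

The classes $L=\xi_++\xi_-$ and $\Gamma=L+\xi_+$ are ample. Evaluating~\eqref{eq:segre} and its
$u$-derivative at $(1,1)$ gives
\[
p_*(L^{r'})=G(1,1)A^r,\qquad r'p_*(L^{r'-1}\xi_+)=\partial_uG(1,1)A^r+r\kappa z.
\]
Here $G(1,1)>0$, because $\int_{W'}L^{r'}A^m>0$. Since $p_*$ is injective on the top degree, we
conclude that
\[
L^{r'-1}\Gamma x=(c_1+c_2s)L^{r'}x
\]
with $c_1,c_2\in\Q$ and $c_2>0$. Lemma~\ref{lem:cut} gives $c_1+c_2s\in\cP$, and we divide by~$c_2$.
\end{proof}

\begin{cor}
\label{cor:real}
There is a ring homomorphism $\varphi\colon\cS\to\R$.
\end{cor}

\begin{proof}
Let $T$ be the set of $s\in\cS$ such that $s+\delta\in\cP$ for all rational $\delta>0$. By
Proposition~\ref{prop:closure} it contains $\Q_{\geq 0}$ and $\cP$, and is closed under addition.
By~\eqref{eq:nonzero} it does not contain~$-1$.

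Let $s,t\in T$, and use Proposition~\ref{prop:archimedean} to choose~$c$ with $c-s-t\in\cP$. For
every rational $\delta>0$, Proposition~\ref{prop:closure} shows that $\cP$ contains
\[
\bigl((s+\delta)(t+\delta)+\delta\bigr)+\delta(c-s-t)=st+\delta(\delta+1+c).
\]
As $\delta$ can be arbitrarily small, $st\in T$. The last hypothesis of Theorem~\ref{thm:krivine}
holds by Proposition~\ref{prop:archimedean}.
\end{proof}

\subsection{Arbitrary degree}
Let $A$ be an ample class on~$W$. For an algebraic class~$z$ of codimension~$j$ we define an
operator of degree zero on $H^*(W)$ by
\[
\widehat z\coloneqq(\ad\Lambda)^j(z).
\]

\begin{lem}
\label{lem:hat}
Let $m\leq\dim W$ and $r=\dim W-m$.
\begin{enumerate}
\item If $(W,R,N)$ is a triple with bottom~$N^m$, and $A\in R^1$, $z\in R^j$, then $\widehat z$
preserves~$N^m$ and acts on it by an element of~$\cD(N)$.
\item If $z$ has codimension~$r$ and $x,y\in P^m(W)$, then
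\[
\int_WA^r(\widehat zx)\,y=(r!)^2\int_Wzxy.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $z$ have codimension~$j$ and let $x\in P^m(W)$. Then $\Lambda x=0$, so
$\widehat zx=\Lambda^jzx$. Write $zx=\sum_aA^au_a$ for the Lefschetz decomposition, with $u_a$
primitive of degree $m+2(j-a)$.

In~(1) the bottom consists of primitive classes. If $j>r$ then $zx=0$, so let $j\leq r$. The $u_a$
lie in~$N$, so only terms with $a\leq j$ occur. The terms with $a<j$ are killed both by~$\Lambda^j$
and by~$A^{r-j}$. Thus
\[
\widehat zx=\frac{j!\,r!}{(r-j)!}\,u_j,\qquad A^{r-j}zx=A^ru_j,
\]
and $\widehat z$ acts as a rational multiple of $(A^{r-j}z)/A^r$.

In~(2) only the term $a=r$ contributes to either side, by orthogonality of the Lefschetz pieces, and
$\Lambda^rA^ru_r=(r!)^2u_r$.
\end{proof}

\begin{prop}
\label{prop:matrices}
Let $z_1,\dots,z_\nu$ be homogeneous algebraic classes on~$W$, and let $b_0,\dots,b_\nu$ be
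symmetric rational $g\times g$ matrices. Then for every~$m$ the eigenvalues of
\[
1\otimes b_0+\sum_{i=1}^\nu\widehat z_i\otimes b_i\qquad\text{on}\qquad H^m(W)\otimes\K^g
\]
lie in~$\cS$.
\end{prop}

\begin{proof}
We may assume $H^m(W)\neq 0$ and, after padding the matrices with zeros, $g\geq 2$.

We first realise the $\widehat z_i$ on a bottom. Let $M$ be the sum of the $H^j(W)$ with
$j\equiv m\bmod 2$, let $M'\subset M$ be the part of degree below~$m$, and put $\beta=\dim M'$. For
each~$t$, the space $M^{\otimes t}$ is a summand of $H^*(W^t)$ for the algebra generated by
algebraic classes pulled back from the factors. Let the symmetric group permute the factors of
$M^{\otimes t}$ without signs. This action commutes with the classes
\[
z^{(t)}\coloneqq\mathrm{pr}_1^*z+\dots+\mathrm{pr}_t^*z,
\]
for $z$ algebraic on~$W$. So $\bigwedge^tM$ is a summand for the algebra they generate, and we get a
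triple on~$W^t$ with ample class~$A^{(t)}$. The operator attached to $z^{(t)}$ is $\widehat z$
acting as a derivation.

For $t=\beta$ the bottom is the line $\bigwedge^\beta M'$, on which this operator is the scalar
$\tr(\widehat z\mid M')$. For $t=\beta+1$ the bottom is $\bigwedge^\beta M'\otimes H^m(W)$, on which
it is $\tr(\widehat z\mid M')+\widehat z$. Let $N_1$ be the module of the product of these two
triples. Its bottom is a line tensored with $H^m(W)$. By Lemma~\ref{lem:hat}(1)
and~\eqref{eq:tensor} we may subtract the two operators, so $\cD(N_1)$ contains every
$\widehat z|_{H^m(W)}$.

We next realise the matrices. Let $E$ be an elliptic curve and let $x,y$ be a basis of $H^1(E)$ such
that $xy$ is the class of a point. Write $x_i,y_i$ for their pullbacks to~$E^g$. For a symmetric
rational matrix~$b$ the class $\theta_b=\sum b_{ij}x_iy_j$ is algebraic, since $x_iy_i$ and
$(x_i+x_j)(y_i+y_j)$ are pullbacks of~$xy$. The class $\theta=\sum x_iy_i$ is ample. The odd
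cohomology $N_2$ of~$E^g$ gives a triple of depth $g-1$ with bottom $\K^g\otimes H^1(E)$, and
\[
(\theta_b\theta^{g-2})/\theta^{g-1}=\frac{\tr(b)-b}{g-1}\otimes 1.
\]
Indeed this is immediate for diagonal~$b$, and the general case follows by an orthogonal change of
basis over~$\overline{\Q}$. As $g\geq 2$, the map $b\mapsto\tr(b)-b$ is a bijection on symmetric
rational matrices. So $\cD(N_2)$ contains $b\otimes 1$ for every such~$b$.

By~\eqref{eq:tensor} the operator in the statement, tensored with the identity of~$H^1(E)$, belongs
to $\cD(N_1\otimes N_2)$.
\end{proof}

Matrix coefficients give access to products of the~$\widehat z_i$, through the linearisation trick
familiar from operator algebras (see for instance~\cite{haagerup}). Let $w$ be a rectangular matrix
over the free algebra $\Q\ang{Z_1,\dots,Z_\nu}$. Write $w^*$ for the matrix obtained by transposing
$w$ and reversing every word.

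\begin{prop}
\label{prop:words}
After the substitution $Z_i=\widehat z_i|_{H^m(W)}$, the operator $1+w^*w$ is invertible.
\end{prop}

\begin{proof}
We can write $w=G_1^{\top}U^{-1}G_2$, where $G_1,G_2$ are rational matrices and $1-U$ is strictly
upper triangular with entries linear in the~$Z_i$. For a single word, put its letters on the
superdiagonal of $1-U$ and take the upper right entry of~$U^{-1}$; in general, take direct sums.
Then $w^*=G_2^{\top}(U^{\top})^{-1}G_1$. Consider
\[
\cH\coloneqq\begin{pmatrix}
0&0&G_1^{\top}&0\\
0&0&0&G_2^{\top}\\
G_1&0&0&-U^{\top}\\
0&G_2&-U&0
\end{pmatrix}.
\]
It has the form $b_0+\sum Z_ib_i$ with symmetric rational~$b_i$. From now on we substitute
$\widehat z_i$ for~$Z_i$. Let $e$ be the projection onto the first two blocks, and put
\[
F(t,u)\coloneqq\det\bigl(\cH+te+u(1-e)\bigr).
\]
By Proposition~\ref{prop:matrices} the values of~$F$ at rational points lie in~$\cS$. By
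interpolation $F\in\cS[t,u]$. Since $U$ is unipotent, taking a Schur complement gives
\begin{equation}
\label{eq:schur}
F(t,0)=\pm\det\begin{pmatrix}t&w\\w^*&t\end{pmatrix}.
\end{equation}

For rational $\delta>0$ put $\Delta=e+\delta^{-1}(1-e)$. Then $F(t,\delta^2t)$ is a power
of~$\delta$ times $\det(t+\Delta\cH\Delta)$. By Proposition~\ref{prop:matrices} again, this
determinant is a product of factors $t+s$ with $s\in\cS$. Applying the homomorphism of
Corollary~\ref{cor:real} to the coefficients, we see that the real polynomial
$(\varphi F)(t,\delta^2t)$ has only real roots. Its limit as $\delta\to 0$ is $(\varphi F)(t,0)$,
which has leading coefficient~$\pm 1$ by~\eqref{eq:schur}. By Hurwitz's theorem the limit also has
only real roots.

Suppose that $w^*wv=-v$ with $v\neq 0$. Whenever $t^2=-1$, the matrix in~\eqref{eq:schur} kills the
vector $(wv,-tv)$. So $t^2+1$ divides $F(t,0)$ in~$\K[t]$, and hence in~$\cS[t]$, as it is monic.
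It then divides $(\varphi F)(t,0)$, a contradiction.
\end{proof}

\subsection{Correspondences}
It remains to write a correspondence and its adjoint as $w$ and~$w^*$. For this we place all the
primitive cohomology of $X$ and~$Y$ of one parity in a single degree of an auxiliary variety.

\begin{proof}[Proof of Theorem~\ref{thm:positivity}]
Let $A_X,A_Y$ be the ample classes of the Hodge forms, put $n=\dim X$ and $n'=\dim Y$, and write
$f(x)=\mathrm{pr}_{Y*}(x\gamma)$ with $\gamma$ algebraic. Since $f$ preserves parity, we can treat
even and odd cohomology separately. Fix $m\geq\max(n,n')$ of the chosen parity. All degrees $i,j$
below have this parity.

On $Q=\P^1\times\P^1$ take the sum of the two rulings as ample class, and let $\pi$ be their
difference. It spans~$P^2(Q)$ and satisfies $\int\pi^2=-2$. Let $\pi_c\in H^{2c}(Q^m)$ be the
product of the pullbacks of~$\pi$ from the first $c$ factors. Put
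\[
W=X\times Y\times Q^m,\qquad V=H^m(W),\qquad r=\dim W-m,
\]
and give $V$ the form $B(v,v')=\eps_m\int_WA^rvv'$. Consider the subspaces
\[
U_{X,i}\coloneqq P^i(X)\cdot\pi_{(m-i)/2},\qquad U_{Y,j}\coloneqq P^j(Y)\cdot\pi_{(m-j)/2}
\]
of $P^m(W)$. As $\eps_m(-1)^{(m-i)/2}=\eps_i$, the restriction of~$B$ to $U_{X,i}\cong P^i(X)$ is a
positive rational multiple of $\eps_i\int_XA_X^{n-i}xx'$. The same holds for~$Y$.

Each of these subspaces~$U$ is a tensor product of Lefschetz pieces of the factors of~$W$. Let
$\Pi$ be the projection of~$V$ onto~$U$ along the other such tensor products. By orthogonality,
$B(\Pi v,u)=B(v,u)$ for $v\in V$ and $u\in U$. If $A_s,\Lambda_s,h_s$ are the operators of one
factor of~$W$, the commutation relations give
\[
\widehat{A_s}=-h_s,\qquad\widehat{A_s^2}=2h_s^2+2h_s-4A_s\Lambda_s.
\]
As $s$ varies these operators commute and are diagonalisable with integer eigenvalues. The kernel of
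$A_s\Lambda_s$ consists of the classes that are primitive in that factor, so $U$ is a joint
eigenspace. Hence $\Pi$ is a rational polynomial in these operators. Since they commute, reversing
the words of this polynomial does not change~$\Pi$.

Now consider the component of~$f$ from $A_X^aP^i(X)$ to $A_Y^bP^j(Y)$, viewed as a map
$g\colon P^i(X)\to P^j(Y)$. It is determined by
\[
\int_YA_Y^{n'-j}g(x)\,y=\int_{X\times Y}\zeta xy\qquad\text{for all }y\in P^j(Y),
\]
where $\zeta$ is the component of $\gamma A_X^aA_Y^{n'-j-b}$ of the appropriate degree. Choose a
homogeneous algebraic class~$\omega$ on~$Q^m$ with $\int\omega\,\pi_{(m-i)/2}\pi_{(m-j)/2}=1$. Then
$\zeta\omega$ has codimension~$r$ on~$W$. By Lemma~\ref{lem:hat}(2) there is a rational multiple~$z$
of $\zeta\omega$ such that $g$, viewed as a map $U_{X,i}\to U_{Y,j}$, equals
\begin{equation}
\label{eq:block}
\Pi_{Y,j}\,\widehat z\,\Pi_{X,i}.
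\end{equation}
The same lemma shows that its adjoint with respect to~$B$ is the reversed expression
$\Pi_{X,i}\,\widehat z\,\Pi_{Y,j}$.

Identify each Lefschetz piece $A_X^aP^i(X)$ with a copy of~$U_{X,i}$, and likewise for~$Y$. Let $w$
be the matrix with entries~\eqref{eq:block}, indexed by pairs of Lefschetz pieces. Then $f$ is the
restriction of~$w$ to the sum of these copies. On each piece the given Hodge form is a positive
rational multiple of~$B$. Collect these multiples in diagonal matrices $D_X$ and~$D_Y$. Then
$f^\dagger f$ is the restriction of
\[
D_X^{-1}w^*D_Yw
\]
to an invariant subspace. A positive rational is a sum of rational squares, so
$D_X^{-1}=G_XG_X^{\top}$ and $D_Y=G_Y^{\top}G_Y$ for rectangular rational matrices $G_X,G_Y$. The
displayed operator then has the same nonzero eigenvalues as $(G_YwG_X)^*(G_YwG_X)$. By
Proposition~\ref{prop:words}, $-1$ is not one of them.
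\end{proof}

\begin{rem}
The argument only controls eigenvalues. It does not exclude a nonzero~$f$ with $f^\dagger f=0$, so
it does not prove the standard conjecture of Hodge type. On the other hand it never requires
$\Lambda$ to be algebraic.
\end{rem}

\section{Derived equivalences}
\label{sec:derived}
Now let $k$ be any field and let $\D(X)\cong\D(Y)$. By Orlov's theorem~\cite{orlovequiv} the
equivalence is a Fourier--Mukai transform, with a kernel~$\cE$ that is unique up to isomorphism. We
use the following standard facts~\cite[Chapter~5]{huybrechts}; see~\cite{lieblicholsson,honigs1}
for the $\ell$-adic setting. The varieties have the same dimension~$n$. The inverse equivalence has
kernel
\begin{equation}
\label{eq:inverse}
\cE'\cong\cE^\vee\otimes\omega_X[n]\cong\cE^\vee\otimes\omega_Y[n].
\end{equation}
The Mukai vector $v(\cE)=\ch(\cE)\sqrt{\td(X\times Y)}$ induces a Galois equivariant isomorphism
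\[
f\colon\bigoplus_i\tH^i(X)\longrightarrow\bigoplus_i\tH^i(Y)
\]
which preserves the parity of~$i$, and whose inverse is induced by~$v(\cE')$. When we compute
pairings we forget the Galois action and use the conventions of the previous sections.

\subsection{The Mukai pairing}
Let $\tau$ act on $H^i$ by~$\eps_i$, and put $(x,x')\coloneqq\int\tau(x)\,x'$. The next lemma is a
variant of a result of C\u{a}ld\u{a}raru~\cite{caldararu}.

\begin{lem}
\label{lem:isometry}
We have $(fx,y)=(x,f^{-1}y)$ for all $x\in H^*(X)$ and $y\in H^*(Y)$.
\end{lem}

\begin{proof}
Write $K_X,K_Y$ for the canonical classes. By~\eqref{eq:inverse} the class $\ch(\cE^\vee)$ is killed
by $e^{K_X-K_Y}-1$, hence also by $K_X-K_Y$. Since $\tau(\td)=\td\cdot e^K$, we get
\[
\tau(v(\cE))=\ch(\cE^\vee)\,e^{(K_X+K_Y)/2}\sqrt{\td}=\ch(\cE^\vee)\,e^{K_X}\sqrt{\td}=(-1)^nv(\cE').
\]
The operator~$\tau$ is multiplicative when one factor is even, and it commutes with
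$\mathrm{pr}_{Y*}$ up to the sign~$(-1)^n$. Therefore
\[
(fx,y)=\int_{X\times Y}\tau(x)\,v(\cE')\,y=(x,f^{-1}y).\qedhere
\]
\end{proof}

\subsection{The grading modulo four}
Choose an ample line bundle on~$X$ defined over~$k$, with class~$A$. Define an operator by
\[
\sigma_X(A^ax)\coloneqq(-1)^aA^{n-i-a}x\qquad\text{for }x\in P^i(X),\ 0\leq a\leq n-i.
\]
It is a Galois equivariant automorphism of $\bigoplus\tH^i(X)$, and it is an involution on the part
with $i\equiv n\bmod 2$. For $x,y\in P^i(X)$ we have
\[
(A^ax,\sigma_XA^ay)=\eps_i\int_XA^{n-i}xy,
\]
and distinct Lefschetz pieces are orthogonal for this pairing. So
$\ang{u,v}\coloneqq(u,\sigma_Xv)$ is a Hodge form. Define $\sigma_Y$ and a Hodge form on~$Y$ in the
same way.

\begin{prop}
\label{prop:intertwiner}
The map $g\coloneqq f\sigma_X+\sigma_Yf$ is a Galois equivariant isomorphism. On the part with
$i\equiv n\bmod 2$ it satisfies $g\sigma_X=\sigma_Yg$.
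\end{prop}

\begin{proof}
By Lemma~\ref{lem:isometry} the adjoint of~$f$ for our Hodge forms is
$f^\dagger=\sigma_X^{-1}f^{-1}\sigma_Y$. Thus
\[
g=f\sigma_X(1+f^\dagger f),
\]
which is invertible by Theorem~\ref{thm:positivity}. Where $\sigma_X$ and~$\sigma_Y$ are
involutions, both $g\sigma_X$ and $\sigma_Yg$ equal $f+\sigma_Yf\sigma_X$.
\end{proof}

We will repeatedly use the Krull--Schmidt theorem for finite-dimensional Galois representations. It
lets us cancel common summands, and shows that $V^{\oplus 2}\cong V'^{\oplus 2}$ implies
$V\cong V'$. We also use that hard Lefschetz gives $\tH^i\cong\tH^{2n-i}$.

\begin{proof}[Proof of Theorem~\ref{thm:modfour}]
First let $j\equiv n\bmod 2$. Take $i=n-2s$, and let $P\subset\tH^i(X)$ be the primitive part. The
representation $\bigoplus_{a=0}^{2s}A^aP$ is a sum of $2s+1$ copies of~$P$. The
involution~$\sigma_X$ exchanges the copies indexed by $a$ and~$2s-a$, and acts on the middle one
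by~$(-1)^s$. So its $+1$-eigenspace consists of $s+1$ copies of~$P$ if $s$ is even, and of $s$
copies if $s$ is odd. This is exactly the number of indices~$a$ with $i+2a\equiv n\bmod 4$. Summing
over~$s$, the $+1$- and $-1$-eigenspaces of~$\sigma_X$ are isomorphic to
\[
\bigoplus_{i\equiv n\bmod 4}\tH^i(X)\qquad\text{and}\qquad\bigoplus_{i\equiv n+2\bmod 4}\tH^i(X),
\]
respectively. The same holds for~$Y$, and Proposition~\ref{prop:intertwiner} identifies the
eigenspaces.

For the other parity, $i\mapsto 2n-i$ exchanges the classes of $n-1$ and~$n+1$ modulo four. So the
two corresponding sums are isomorphic to each other, for $X$ and for~$Y$. Their direct sums are
identified by~$f$, and Krull--Schmidt finishes the proof.
\end{proof}

\begin{cor}
Derived equivalent smooth projective varieties over~$\F_q$, of any dimension, satisfy
\[
\#X(\F_q)\equiv\#Y(\F_q)\pmod{q^2-1}.
\]
\end{cor}

\begin{proof}
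Let $t_i$ be the trace of geometric Frobenius on $\tH^i(X)$. It lies in $\Z[1/q]$, because the trace
on~$H^i$ is an integer~\cite{weil1}. The trace formula reads
\[
\#X(\F_q)=\sum_i(-1)^iq^{\lfloor i/2\rfloor}t_i.
\]
Modulo $q^2-1$ the coefficient of~$t_i$ depends only on~$i$ modulo four, so
Theorem~\ref{thm:modfour} applies.
\end{proof}

\subsection{Low dimensions}
The last ingredient is a theorem of Popa and Schnell~\cite{popaschnell}, extended to arbitrary
fields by Achter, Casalaina-Martin, Honigs and Vial in the appendix to~\cite{honigs2}. It says that
if $\D(X)\cong\D(Y)$, then the abelian varieties $\Pic^0(X)_{\mathrm{red}}$ and
$\Pic^0(Y)_{\mathrm{red}}$ are isogenous over~$k$. In particular
\begin{equation}
\label{eq:h1}
\tH^1(X)\cong\tH^1(Y).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:fourfolds}]
For $n=4$ and $j=0,1,2$, the representations in Theorem~\ref{thm:modfour} are
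\begin{align*}
\tH^0\oplus\tH^4\oplus\tH^8&\cong\Q_\ell^{\oplus 2}\oplus\tH^4,\\
\tH^1\oplus\tH^5&\cong\tH^1\oplus\tH^3,\\
\tH^2\oplus\tH^6&\cong(\tH^2)^{\oplus 2}.
\end{align*}
By~\eqref{eq:h1} and Krull--Schmidt we get $\tH^i(X)\cong\tH^i(Y)$ for $i\leq 4$, and then for
all~$i$ by hard Lefschetz. Untwisting gives the isomorphisms in the statement. Over a finite field,
the zeta function is the alternating product of the polynomials $\det(1-t\,\mathrm{Frob}\mid H^i)$,
so it is the same for $X$ and~$Y$.
\end{proof}

\begin{cor}
Let $X$ and~$Y$ be derived equivalent of dimension~$n$. Their Galois representations in degree~$i$
are isomorphic if $n=5$ and $i$ is odd, if $n=6$ and $i=4,8$, and if $n=7$ and $i=5,9$.
\end{cor}

\begin{proof}
For $n=5$ the cases $j=1,3$ of Theorem~\ref{thm:modfour} concern
$(\tH^1)^{\oplus 2}\oplus\tH^5$ and $(\tH^3)^{\oplus 2}$. For $n=6$ the case $j=0$ concerns
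$(\Q_\ell\oplus\tH^4)^{\oplus 2}$. For $n=7$ the case $j=1$ concerns
$(\tH^1\oplus\tH^5)^{\oplus 2}$. Now cancel as above.
\end{proof}

\begin{rem}
For fivefolds the case $j=0$ also shows that $\tH^2\oplus\tH^4$ is a derived invariant. So derived
equivalent fivefolds over a finite field have the same zeta function as soon as Frobenius has the
same eigenvalues on their second cohomology. We do not know how to prove this last condition.
\end{rem}

\end{document}
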